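\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\Leh}{\lambda_{\mathrm{Lehmer}}}
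\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Res}{Res}

\title{Dilatations and a Nielsen--Thurston Classification\\
in Generalised Braid Groups of Indefinite Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Heng showed that a rank two generalised braid which is neither periodic nor
reducible has positive mass growth on the zigzag category. We establish such a
classification in every rank, for all connected Coxeter graphs that are neither
spherical nor affine: either a braid normalises a non-trivial proper parabolic
subgroup, or it stretches every object in the orbits of the standard spherical
objects exponentially.

We also bound the dilatation. If $\varrho$ is the spectral radius of the Coxeter
graph, the dilatation $\lambda$ of any braid lying in no proper parabolic
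subgroup satisfies $\lambda+\lambda^{-1}\geq\varrho^2-2$, and this is sharp for
every bipartite graph. In particular, the least dilatation of such a braid, over
all of these groups, is Lehmer's number. Both results come from a collar theorem,
which bounds the dimensions of morphism spaces from below by a non-negative
linear form.
\end{abstract}

\section*{Introduction}

\subsection*{Context: surfaces, categories and braids}
The Nielsen--Thurston classification says that a mapping class which is neither
periodic nor reducible stretches every essential simple closed curve
exponentially. Dimitrov, Haiden, Katzarkov and Kontsevich \cite{DHKK} made it
possible to ask for the same statement about autoequivalences of a triangulated
category, with objects in place of curves and mass in place of length.

The generalised braid groups (Artin--Tits groups) $\B(\Gamma)$ are a natural
place to ask. Most of them come with no faithful model on a surface, but each acts
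on a category $\cK$ of complexes over a zigzag algebra. This action is due to
Khovanov and Seidel \cite{KS} in type $A$, to Heng \cite{Heng} in rank two and to
Heng and Licata \cite{HL} in general. The following was known about its dynamics.
\begin{enumerate}
\item In type $A$, morphism spaces compute intersection numbers of arcs
\cite{KS}, so Thurston's theory applies.
\item Heng \cite{Heng} proved the classification for the groups $\B(I_2(n))$,
where pseudo-Anosov braids have dilatation at least $2$. His proof uses the mass
automata of \cite{BDL}, and he left higher rank open.
\item In higher rank, exponential growth is known for special families of
elements, such as the Penner type products on trees of Bae and Lee \cite{BL}.
See also \cite{FFHKL}, and \cite{GWX} for products of symplectic Dehn twists.
\end{enumerate}
On the algebraic side, the action has recently been used to prove the $K(\pi,1)$
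conjecture \cite{OAIa} and to show that intersections of parabolic subgroups are
parabolic \cite{OAIb}. We rely on the second of these papers to pass from the
category back to the group.

\subsection*{The main results}
Let $\Gamma$ be a connected Coxeter graph with vertex set $S$. Let $\varrho$ be
the spectral radius of the matrix with zero diagonal and off-diagonal entries
$2\cos(\pi/m_{st})$. The graph is spherical if $\varrho<2$ and affine if
$\varrho=2$. In all other cases it is of \emph{indefinite type}.

A braid is \emph{periodic} if a positive power of it is central. A non-periodic
braid is \emph{reducible} if a positive power normalises a non-trivial proper
parabolic subgroup, and, as in \cite{Heng}, the remaining braids are called
\emph{pseudo-Anosov}. In indefinite type only the identity is periodic
\cite{OAIa}. Write $|X|$ for the mass of $X\in\cK$ and $P_s$ for the standard
spherical objects. The objects $gP_s$ play the role of simple curves.

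\begin{maintheorem}\label{thmA}
Let $\Gamma$ be connected and of indefinite type, and let $\beta\in\B(\Gamma)$.
Then $\beta$ normalises a non-trivial proper parabolic subgroup, or else
\[
\limsup_{n\to\infty}|\beta^n gP_s|^{1/n}\ \geq\ \varrho-1\ >\ 1
\qquad\text{for all } g\in\B(\Gamma),\ s\in S.
\]
In particular, a pseudo-Anosov braid stretches every object $gP_s$ exponentially.
\end{maintheorem}

The \emph{dilatation} $\lambda(\beta)$ is the exponential of the mass growth of
$\beta$ at $t=0$. A braid is \emph{essential} if it lies in no proper parabolic
subgroup. Define $\lambda_\Gamma>1$ by
\[
\lambda_\Gamma+\lambda_\Gamma^{-1}=\varrho^2-2 .
\]

\begin{maintheorem}\label{thmB}
Let $\Gamma$ be connected and of indefinite type. Every essential braid, and in
particular every pseudo-Anosov braid, satisfies
$\lambda(\beta)\geq\lambda_\Gamma$. If $\Gamma$ is bipartite, equality holds for
the bipartite Coxeter braid.
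\end{maintheorem}

Let $\Leh=1.17628\ldots$ be the largest real root of
$x^{10}+x^9-x^7-x^6-x^5-x^4-x^3+x+1$.

\begin{maincorollary}\label{corC}
The least dilatation of an essential braid, over all connected graphs of
indefinite type, is $\Leh$. It is attained in type $E_{10}$. For an arbitrary
Coxeter graph, a braid with $\lambda(\beta)<\Leh$ lies in a parabolic subgroup all
of whose irreducible components are spherical or affine.
\end{maincorollary}

The closest earlier statement is McMullen's theorem \cite{McM} that an element of
a Coxeter group has spectral radius $1$ or at least $\Leh$. That theorem concerns
the linear action on the root space, where pure braids act trivially.
Theorem~\ref{thmB} applies whatever the image of the braid in the Coxeter group or
in the Burau representation.

\subsection*{Outline of the paper}
We construct no automata. Instead, we add up the iterates of an object with
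decaying weights, so that $\beta$ changes the sum $L$ by a controlled factor. We
then move $L$ by a braid into a position in which its intersection number with
\emph{every} object has a linear lower bound. This is the collar theorem,
Theorem~\ref{collar}. Comparing the two estimates gives the results.

Section~\ref{sec:background} contains the background. Section~\ref{sec:framed}
proves an inequality for spherical subgraphs by surgery on complexes, and is the
core of the paper. Section~\ref{sec:collar} deduces the collar theorem, and
Section~\ref{sec:class} proves the main results. An afterword records what we do
not prove.

\subsection*{Notation and conventions}
We work over $\C$. Complexes are bounded and carry a cohomological and an internal
grading. We write $\Hom^*$ for the total morphism space in the homotopy category,
summed over both shifts, and we suppress shifts of objects. Inequalities between
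vectors are meant coordinatewise, and $e_s$ is a coordinate vector.

\section{Background}\label{sec:background}

\subsection{Coxeter graphs and parabolic subgroups}
Put $b_{ss}=0$ and $b_{st}=2\cos(\pi/m_{st})$ for $s\neq t$, with $b_{st}=2$ if
$m_{st}=\infty$. Let $C=2I-b$. For $T\subseteq S$, let $C_T$ be the principal
submatrix of $C$ and let $\B_T\subseteq\B=\B(\Gamma)$ be generated by the
$\sigma_s$ with $s\in T$. Conjugates of the $\B_T$ are \emph{parabolic subgroups}.
The set $T$ is \emph{spherical} if its Coxeter group is finite. Equivalently,
$C_T$ is positive definite, and then $C_T^{-1}$ has non-negative entries. For
connected $\Gamma$ we fix a vector $v>0$ with $bv=\varrho v$.

\begin{theorem}\label{parabolic}
\begin{enumerate}[(i)]
\item \cite[Theorem 1.1, Corollary 1.2]{OAIb} Every subset of $\B$ lies in a unique
smallest parabolic subgroup, its parabolic closure.
\item \cite[Theorem 1.1]{BP} A parabolic subgroup contained in $\B_T$ equals
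$h\B_Jh^{-1}$ for some $J\subseteq T$ and $h\in\B_T$.
\end{enumerate}
\end{theorem}

By (ii), a strictly increasing chain of non-trivial proper parabolic subgroups has
fewer than $|S|$ members.

\subsection{The zigzag category}
Let $\Gamma^+$ be obtained by joining a new vertex $s'$, called a \emph{leaf}, to
each $s\in S$ by an edge with label $3$. We extend $b$ and $C$ to $\Gamma^+$ when
needed, and we call the vertices of $\Gamma^+$ \emph{colours}. We use the
construction of \cite{HL} with the conventions of \cite[\S2]{OAIb}.

Let $\cC$ be the product of one Temperley--Lieb--Jones fusion category for each
edge with finite label at least $4$. Each edge carries an object $D_{st}$ of
dimension $b_{st}$. This is $\one$ for the label $3$, $\one\oplus\one$ for the
label $\infty$, and otherwise the generating object of the corresponding factor.
There is a projective $P_{s,D}$ for each colour $s$ and each $D\in\cC$. Morphisms
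$P_{s,D}\to P_{t,E}$ are graded by path length. In lengths $0$ and $2$ they form
$\Hom_\cC(D,E)$ if $s=t$, in length $1$ they form $\Hom_\cC(D,D_{st}\otimes E)$ if
$s$ and $t$ are adjacent, and there are no others.

The indecomposable projectives $P_\alpha$ are indexed by the pairs $\alpha=(s,D)$
with $D$ simple. We call $\alpha$ a \emph{vertex} of colour $s$ and \emph{weight}
$w_\alpha=\dim D\geq1$. The $P_\alpha$ are the projectives over the ordinary zigzag
algebra of a multigraph, with say $n_{\alpha\gamma}$ edges between $\alpha$ and
$\gamma$. Thus each edge gives two opposite \emph{arrows}, and each vertex has a
\emph{loop} $\theta$ of length $2$. An arrow followed by its opposite is a loop, and
all other products of paths of positive length vanish. Taking the coefficient of
the loops is a symmetric non-degenerate trace. For $\alpha$ of colour $s$,
\begin{equation}\label{weights}
\sum_{\gamma\text{ of colour }t}n_{\alpha\gamma}w_\gamma=b_{st}w_\alpha .
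\end{equation}

Let $\cK^+$ be the homotopy category of complexes of graded projectives, and let
$\cK\subset\cK^+$ consist of the complexes with colours in $S$. Put
$P_s=P_{s,\one}$ and $E_s=P_{s',\one}$. An object $H\in\cC$ acts by
$P_{s,D}\otimes H=P_{s,D\otimes H}$, and the dual of $H$ gives a two-sided adjoint.
For $s\in S$ put
\begin{equation}\label{twist}
\sigma_sX=\cone\Big(\bigoplus_{\alpha\text{ of colour }s}
P_\alpha\otimes_\C\Hom(P_\alpha,X)\longrightarrow X\Big).
\end{equation}

\begin{theorem}\label{action}
\begin{enumerate}[(i)]
\item \cite{HL}, \cite[\S2]{OAIb} The bimodule complexes defining \eqref{twist} are
invertible and satisfy the braid relations up to homotopy. The inverse of
$\sigma_s$ is given by the dual coevaluation cone. The resulting action of $\B$ on
$\cK^+$ preserves $\cK$ and commutes with the functors $-\otimes H$.
\item \cite[\S1.2]{OAIb} For $t\in S$, we have $gE_t\cong E_t$ if and only if
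$g\in\B_{S\setminus\{t\}}$.
\end{enumerate}
\end{theorem}

Part (ii) is the identity $H(S,1)=A_X$ of \cite{OAIb} for $X=S\setminus\{t\}$.
Neither it nor Theorem~\ref{parabolic} is used before Section~\ref{sec:class}.

\subsection{Minimal complexes and mass}
A complex is \emph{minimal} if its differential $\partial$ has no component of
length $0$. By Gaussian elimination, every complex is the direct sum of a
contractible complex and a minimal one, and the latter is unique up to isomorphism.
A minimal complex $X$ has a bigraded multiplicity space $M_\alpha$ at each vertex.
The arrows of $\partial$ that leave and enter $\alpha$ give maps
\[
M_\alpha\xrightarrow{\ \out_\alpha\ }
\bigoplus_{\text{edges }\alpha-\gamma}M_\gamma
\xrightarrow{\ \inn_\alpha\ }M_\alpha .
\]
The equation $\partial^2=0$ says exactly that $\inn_\alpha\out_\alpha=0$ for all
$\alpha$. It places no condition on the loops of $\partial$.

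As in \cite{Heng}, a summand $P_\alpha\langle k\rangle[l]$ has \emph{level} $l-k$.
A component of length $\ell$ raises the level by $\ell-1$ if it belongs to a
differential, and by $\ell$ if it belongs to a chain map.

\begin{lemma}\label{formula}
Let $X$ be minimal. Then $\sigma_sX$ is homotopy equivalent to a complex with the
same summands as $X$ in all colours other than $s$, and with multiplicity space
$\big(\bigoplus_{\alpha-\gamma}M_\gamma\big)\oplus M_\alpha$ at each $\alpha$ of
colour $s$. The $M_\gamma$ keep their levels, the levels of $M_\alpha$ are lowered
by one, and the only components of length $0$ are the maps $\pm\inn_\alpha$. The
same holds for $\sigma_s^{-1}X$, with the levels of $M_\alpha$ raised by one and
with $\out_\alpha$ in place of $\inn_\alpha$.
\end{lemma}
\begin{proof}
The parts of $\Hom(P_\alpha,X)$ of lengths $0,1,2$ are $M_\alpha$,
$\bigoplus M_\gamma$ and $M_\alpha$. In the cone \eqref{twist} their levels are
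changed by $1$, $0$ and $-1$. Cancel the first part against the summands $P_\alpha$
of $X$. Every other component entering those summands has positive length, so no
new component of length $0$ appears. The second statement is dual.
\end{proof}

For minimal $X$ define the \emph{dimension vector} and the \emph{mass} by
\[
d_s(X)=\sum_{\alpha\text{ of colour }s}w_\alpha\dim M_\alpha,
\qquad |X|=\sum_{s\in S}d_s(X).
\]
For a general complex we use its minimal model. Each $d_s$ is subadditive on cones,
is either $0$ or at least $1$, and satisfies $d_s(X\otimes H)=\dim(H)d_s(X)$. The
twist $\sigma_s$ changes only the coordinate $d_s$.

Put $G=\bigoplus_{s\in S}P_s$. Subadditivity gives $|gX|\leq|gG|\,|X|$ for
$X\in\cK$. Hence
\[
\lambda(\beta)=\lim_{n\to\infty}|\beta^nG|^{1/n}
\]
exists and is invariant under conjugation. The number $|X|$ is the mass of $X$ for
the stability condition on the heart of linear complexes with
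$Z(P_\alpha)=\sqrt{-1}\,w_\alpha$. So $\log\lambda(\beta)$ is the mass growth at
$t=0$ studied in \cite{DHKK,Ikeda,Heng}.

\subsection{Intersection numbers}
Define
\[
i(X,Y)=\sum_{H\in\cC\text{ simple}}\dim(H)\,\dim\Hom^*(X,Y\otimes H).
\]
This is $\B$-invariant. We refer to any sum over $H$ of this form as a
\emph{weighted dimension}. For $D$ simple, duality in $\cC$ gives
\begin{equation}\label{regular}
\sum_H\dim(H)\,[E\otimes H:D]=\dim(E)\dim(D).
\end{equation}
Together with adjunction, this implies $i(X\otimes H,Y)=\dim(H)\,i(X,Y)$.

Let $X$ and $Y$ be minimal. Split their morphism complex by path length as
$V^0\oplus V^1\oplus V^2$. By \eqref{regular}, $V^0$ and $V^2$ have weighted
dimension $d(X)\cdot d(Y)$, and $V^1$ has weighted dimension $d(X)\cdot b\,d(Y)$.
The differential $\delta$ raises path length. Its image therefore lies in
$\delta V^0+V^2$, and the cohomology has dimension at least
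$\dim V^1-\dim V^0-\dim V^2$. That is,
\begin{equation}\label{euler}
i(X,Y)\geq-d(X)\cdot Cd(Y).
\end{equation}
If $d_{t'}(X)=0$, the morphism complexes between $X$ and $E_t$ consist of arrows
only, so
\begin{equation}\label{leaf}
i(E_t,X)=i(X,E_t)=d_t(X).
\end{equation}

\begin{lemma}\label{inverse}
If $\Gamma$ is connected and of indefinite type, then
$\lambda(\beta^{-1})=\lambda(\beta)$.
\end{lemma}
\begin{proof}
By \eqref{euler},
\[
(\varrho-2)\,v\cdot d(\beta^nG)\leq\sum_sv_s\,i(P_s,\beta^nG)
=\sum_sv_s\,i(\beta^{-n}P_s,G).
\]
The right side is at most a constant times $|\beta^{-n}G|$. Now exchange $\beta$
and $\beta^{-1}$.
\end{proof}

A \emph{weighted object} is a countable formal sum $L=\sum_jc_jL_j$ of objects with
real coefficients $c_j>0$, such that $\sum_jc_j\,d(L_j)$ converges in every colour.
Braids act termwise, and $d$ and $i(X,-)$ extend linearly. The resulting sums
converge, by Lemma~\ref{formula} and the count of $V^0,V^1,V^2$ above.

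\section{Framed complexes and the harmonic inequality}\label{sec:framed}

Throughout this section we fix a non-empty spherical subset $T\subseteq S$.

\subsection{Framed complexes}
Let $\tilde A$ be the zigzag algebra on the colours $s$ and $s'$ with $s\in T$.
Vertices with colour in $T$ are called \emph{interior}, and each interior vertex
$\alpha$ is joined to exactly one leaf vertex $\alpha'$. Let $A$ be the quotient of
$\tilde A$ by the loops at the leaf vertices.

\begin{definition}
A \emph{framed complex} is a complex of graded projective $A$-modules whose
differential has no component of length $0$ between leaf summands. Its \emph{frame}
is the collection of multiplicity spaces $N_\alpha$ of the leaves $\alpha'$. For
framed complexes $X$ and $Y$, we let $\Hom_\rel(X,Y)$ be the subcomplex of the
morphism complex formed by the maps that induce zero on the frames.
\end{definition}

In this section $d(X)\in\R^T$ and $|X|$ refer to the interior colours, and
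$n(X)\in\R^T$ is given by $n_s(X)=d_{s'}(X)$. We write $i_\rel(X,Y)$ for the
weighted dimension of the cohomology of $\Hom_\rel(X,Y)$. If a chain map induces
zero on the frames, its cone is framed. On such cones $n$ is additive and
$i_\rel(-,Y)$ is subadditive.

Formula \eqref{twist} defines an action of $\B_T$ on framed complexes, commuting
with $-\otimes H$. Indeed, the bimodules in Theorem~\ref{action}(i) are sums of
shifts of $\tilde A$ and of $\tilde A1_\alpha\otimes 1_\gamma\tilde A$, where
$1_\alpha,1_\gamma$ are idempotents of interior vertices. Passing to $A$ changes
neither the latter bimodules nor their tensor products, so the homotopy
equivalences descend. Lemma~\ref{formula} still holds. The action fixes the frames
and the maps induced on them. By the long exact sequence of $\Hom_\rel$, it
therefore preserves $i_\rel$.

As before we have $i_\rel(X\otimes H,Y)=\dim(H)\,i_\rel(X,Y)$, and the arguments for
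\eqref{euler} and \eqref{leaf} give
\begin{gather}
i_\rel(X,Y)\geq\big(n(X)-C_Td(X)\big)\cdot d(Y)+d(X)\cdot n(Y),\label{releuler}\\
d_s(hX)=i_\rel(X,h^{-1}E_s)\qquad(h\in\B_T,\ s\in T).\label{relleaf}
\end{gather}

\begin{proposition}[Harmonic inequality]\label{harmonic}
Let $L$ be a weighted framed complex and put $u=C_T^{-1}n(L)$. Suppose that
$d(hL)\geq u$ for all $h\in\B_T$. Then
\[
i_\rel(X,L)\geq n(X)\cdot u\qquad\text{for every framed complex }X.
\]
\end{proposition}

The vector $u$ is the harmonic extension of the frame, a device also used in
\cite{OAIa,OAIb}. The hypothesis is the conclusion for the special complexes
$X=h^{-1}E_s$. To reach all $X$, we show that surgery would improve a nearly optimal
counterexample by a definite amount. This takes three lemmas.

\subsection{Removing and creating returns}
Write $\iota_\alpha:N_\alpha\to M_\alpha$ and $\pi_\alpha:M_\alpha\to N_\alpha$ for
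the arrows of a framed complex between $\alpha'$ and $\alpha$. We call
$r_\alpha=\pi_\alpha\iota_\alpha$ the \emph{return} at $\alpha$. If the differential
is lifted to $\tilde A$, its square is $r\theta$, supported on the leaves, whichever
lift is chosen. It follows that the rank of $r_\alpha$ is unchanged on passing to the
minimal model.

The first lemma adapts to complexes the linear algebra behind transversal slices in
quiver varieties \cite{Nak}.

\begin{lemma}\label{remove}
Let $X$ be a minimal framed complex with $r_\alpha\neq0$, where $\alpha$ has colour
$s$. There is a minimal framed complex $X^\circ$ with
$\rank r_\alpha(X^\circ)\geq\rank r_\alpha(X)-4$ such that, for all framed $Y$,
\[
n(X^\circ)=n(X)-w_\alpha C_Te_s,\qquad
i_\rel(X^\circ,Y)=i_\rel(X,Y)-w_\alpha n_s(Y).
\]
\end{lemma}
\begin{proof}
We drop the index $\alpha$ from $\iota$ and $\pi$. Choose a homogeneous
$z\in N_\alpha$ with $z'=\pi\iota z\neq0$, and a homogeneous functional $\varphi$
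with $\varphi(z')=1$. Put $m=\iota z$ and $\psi=\varphi\pi$. Then $\psi(m)=1$, while
$\varphi(z)=\psi\iota(z')=0$ for degree reasons. Hence
\[
M_\alpha=\C m\oplus M^\circ,\qquad N_\alpha=\C z\oplus\C z'\oplus N^\circ,
\]
where $M^\circ=\ker\psi$ and $N^\circ=\ker\varphi\cap\ker\psi\iota$.

To form $X^\circ$, delete the summands $m,z,z'$. For each edge $e$ from $\alpha$ to
an interior vertex $\gamma$, add a leaf summand $m_e$ at $\gamma'$ in the bidegree of
$m$. The arrows along $e$ between $m$ and $M_\gamma$ become the arrows between $m_e$
and $M_\gamma$. The relation $\inn_\gamma\out_\gamma=0$ is unchanged. The relation at
$\alpha$ is the compression of the old one to $M^\circ$, because the term passing
through $z$ has image in $\C m$ and the term passing through $z'$ vanishes on
$M^\circ$. So $X^\circ$ is a minimal framed complex. Its return at $\alpha$ is the
compression of $r_\alpha$ to $N^\circ$, which gives the bound on the rank. The
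formula for $n(X^\circ)$ follows from \eqref{weights}.

Let $Y$ be minimal, with multiplicity spaces $M'$ and $N'$. Identify the arrows
$m\to M'_\gamma$ along $e$ with the arrows $m_e\to M'_\gamma$. As a graded space,
$\Hom_\rel(X,Y)$ is then the sum of $\Hom_\rel(X^\circ,Y)$ and five further pieces:
\[
\begin{array}{lll}
U_0:\ m\to M'_\alpha\text{ of length }0,\quad&
U_1:\ \text{arrows }z\to M'_\alpha,\quad&
F:\ \text{arrows }m\to N'_\alpha,\\[2pt]
W_1:\ \text{arrows }z'\to M'_\alpha,&
W_2:\ \text{loops }m\to M'_\alpha.
\end{array}
\]
The components $U_0\to U_1$ and $W_1\to W_2$ of the differential are isomorphisms.
Only $U_0$ maps into $U_1$, since $\iota z=m$. Also $W_1$ maps only into $W_2$, since
$\varphi\pi=\psi$ and paths of length two starting at a leaf vanish in $A$. So
Gaussian elimination of these two pairs alters no other component. The piece $F$
receives only from $U_0$ and maps only into $W_2$, so it now splits off with zero
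differential. By the construction of $X^\circ$, what remains is the complex
$\Hom_\rel(X^\circ,Y)$. The two cohomologies thus differ in dimension by
$\dim N'_\alpha$. Apply this to each $Y\otimes H$ and use \eqref{regular}.
\end{proof}

\begin{lemma}\label{double}
Let $X$ be an indecomposable minimal framed complex with at least two leaf summands.
There is a chain map $\xi$ from a shift of $X$ to $X$, inducing zero on the frames,
such that
\[
\rank r_\alpha(\cone\xi)\geq\dim N_\alpha(X)\qquad\text{for all }\alpha.
\]
\end{lemma}
\begin{proof}
Lift $(X,\partial)$ to $\tilde A$. Its graded endomorphisms over $\tilde A$ form a
space $\mathfrak n\oplus\mathfrak r\oplus\mathfrak n\theta$. Here $\mathfrak n$
consists of the components of length $0$ between leaves, $\mathfrak n\theta$ consists
of the loops at leaves, and $\mathfrak r=\Hom_\rel(X,X)$. Let $\langle f,g\rangle$ be
the supertrace of the loop coefficient of $fg$, with signs given by cohomological
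degree. This pairing is non-degenerate, and
$\mathfrak r^\perp=\mathfrak n\oplus\mathfrak n\theta$.

The operator $\delta=[\partial,-]$ satisfies
$\langle\delta f,g\rangle=\pm\langle f,\delta g\rangle$ on homogeneous elements.
Hence $g$ is orthogonal to $\delta\mathfrak r$ if and only if $\delta g$ has no
component in $\mathfrak r$. Since $\delta g$ never has a component in $\mathfrak n$,
this says that $g$ is a cycle over $A$. Now let $D\in\mathfrak n$ have bidegree zero.
We conclude that $D\theta\in\delta\mathfrak r$ provided that
$\langle D\theta,g\rangle=0$ for all chain endomorphisms $g$ of $X$ over $A$ of
bidegree zero.

These endomorphisms form a local algebra. So the frame has a homogeneous basis in
which each of them is a scalar plus a strictly triangular matrix. The basis has at
least two elements, so there is an invertible diagonal matrix $D$ of supertrace zero,
and this $D$ satisfies the condition. Choose a homogeneous $\xi\in\mathfrak r$ with
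$\delta\xi=D\theta$. Over $A$ it is a chain map from a shift of $X$ to $X$. The return
of its cone has $\pm D$ as an off-diagonal block.
\end{proof}

\subsection{Untwisting}
Let $X$ be a minimal framed complex. Call $s\in T$ a \emph{top sink} if some
$\out_\alpha$ of colour $s$ has a kernel in the highest level of $X$. Call it a
\emph{bottom source} if some $\inn_\alpha$ of colour $s$ has a cokernel in the lowest
level. The loops of $\partial$ raise the level. So a top sink gives a chain map
$P_\alpha\to X$, and a bottom source gives a chain map $X\to P_\alpha$, each with a
non-zero component of length $0$.

By Lemma~\ref{formula}, $\sigma_s$ never raises the highest level, and it lowers the
lowest level only if $s$ is a bottom source. Dually, $\sigma_s^{-1}$ never lowers the
lowest level, and it raises the highest level only if $s$ is a top sink.

Let $\ell_T$ be the length of the longest element in the Coxeter group of $T$. The
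next proof follows the extreme degree method of Brav and Thomas \cite{BT}.

\begin{lemma}\label{untwist}
Let $X$ be a minimal framed complex with levels in $[-c,c]$, whose frame is non-zero
and lies in level $0$. There is $h\in\B_T$ of word length at most $(2c+1)\ell_T$ such
that one of the following holds for the minimal model $Y$ of $hX$:
\begin{enumerate}[(a)]
\item $n(Y)-C_Td(Y)\geq0$;
\item for some simple $H\in\cC$, there is a chain map $f$ from a shift of
$Y\otimes H$ to $Y$ which induces zero on the frames and has a non-zero component of
length $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $s$ is both a bottom source and a top sink of $Y$, with maps
$Y\to P_\gamma$ and $P_\alpha\to Y$. Choose $H$ so that $P_\alpha$ is a summand of
$P_\gamma\otimes H$. Then the composite
$Y\otimes H\to P_\gamma\otimes H\to P_\alpha\to Y$ gives (b). So we may assume that
this never happens during the following procedure.

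Suppose that the highest level is $k>0$. Among the summands of level $k$, one of
largest cohomological degree gives a top sink $s$. Apply $\sigma_s$, which does not
enlarge the range of levels, and repeat for as long as the highest level is $k$.

We claim that the resulting word is reduced. Otherwise, at the first failure, we have
a reduced word $s_j\cdots s_1$ and a top sink $s$ of
$\sigma_{s_j}\cdots\sigma_{s_1}X$ such that $ss_j\cdots s_1$ is not reduced. Then
$\sigma_{s_j}\cdots\sigma_{s_1}=\sigma_sh'$ for a positive braid $h'$. The top sink
gives a map $P_\alpha\to\sigma_sh'X$, with $P_\alpha$ in level $k$, which is not
null-homotopic. Hence there is a non-zero map $\sigma_s^{-1}P_\alpha\to h'X$. Its
source is a projective in level $k+1$, while its target has levels at most $k$. This
is impossible, because chain maps do not lower levels. So the highest level drops after
at most $\ell_T$ steps.

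In this way we bring the highest level down to $0$, and dually we bring the lowest level
up to $0$. Now put $z=n-C_Td$, and suppose that $z_s<0$. Since $s$ is not both a top
sink and a bottom source, Lemma~\ref{formula} shows that one of $\sigma_s^{\pm1}$ keeps
the complex in level $0$ and replaces $d_s$ by $d_s+z_s$. This replaces $z$ by its
reflection $z-z_sC_Te_s$. After at most $\ell_T$ such steps, $z$ lies in the fundamental
chamber, which is (a).
\end{proof}

\subsection{Proof of the harmonic inequality}
\begin{proof}[Proof of Proposition~\ref{harmonic}]
Suppose that the inequality fails for some $X_0$. Choose numbers $\epsilon_h>0$, for
$h\in\B_T$, which decay so fast that
\[
\Psi(X)=n(X)\cdot u-i_\rel(X,L)-\sum_{h\in\B_T}\epsilon_h|hX|
\]
is finite for all $X$, and which are so small that $\Psi(X_0)>0$. Measure the frame by
$\nu(X)=n(X)\cdot C_T^{-1}(1,\dots,1)$. Let $\kappa$ be the supremum of $\Psi/\nu$ over
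the complexes with non-zero frame. Then $0<\kappa<\infty$, and $\Psi\leq\kappa\nu$ on
all framed complexes. Both $\Psi$ and $\nu$ are additive on direct sums.

\emph{Step 1: there is $\eta>0$ such that $\Psi(X)\leq(1-\eta)\kappa\nu(X)$ for every
indecomposable $X$ with at least two leaf summands.}
Choose $\alpha$ maximising $w_\alpha\dim N_\alpha$. Then
$w_\alpha\dim N_\alpha\geq8\eta\nu(X)$ for a constant $0<\eta<1$ independent of $X$. Let
$X'$ be the minimal model of the cone in Lemma~\ref{double}. We have
$\Psi(X')\geq2\Psi(X)$ and $\nu(X')=2\nu(X)$.

We can apply Lemma~\ref{remove} to $X'$ at $\alpha$ at least $\frac14\dim N_\alpha$ times.
Each application lowers $\nu$ by $w_\alpha$. It leaves $n\cdot u-i_\rel(-,L)$ unchanged,
because $C_Tu=n(L)$. By \eqref{relleaf} it increases none of the masses $|h(-)|$. The
resulting complex $X''$ therefore satisfies
\[
2\Psi(X)\leq\Psi(X'')\leq\kappa\nu(X'')\leq2(1-\eta)\kappa\nu(X).
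\]

\emph{Step 2: a single leaf summand.}
Let $0<\varepsilon<\eta\kappa$. By additivity there is an indecomposable minimal $X$ with
$\Psi(X)>(\kappa-\varepsilon)\nu(X)>0$. By Step 1 it has exactly one leaf summand, which
we place in level $0$. Thus $n(X)$ is bounded independently of $\varepsilon$. So is the
number of summands of $X$, since $\epsilon_1|X|\leq n(X)\cdot u$. The differential changes
levels by $0$ or $1$, so the levels of the indecomposable $X$ form an interval. Hence
Lemma~\ref{untwist} applies, with $h$ in a finite set that does not depend on
$\varepsilon$. Let $Y$ be the minimal model of $hX$.

In case (a), we use \eqref{releuler}, the hypothesis $d(hL)\geq u$ and the equality
$n(hL)=C_Tu$ to get
\[
i_\rel(X,L)=i_\rel(Y,hL)\geq\big(n(Y)-C_Td(Y)\big)\cdot u+d(Y)\cdot C_Tu=n(X)\cdot u.
\]
This contradicts $\Psi(X)>0$.

In case (b), put $X'=h^{-1}\cone(f)$ and $a=1+\dim H$. Then $n(X')=a\,n(X)$, while
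$i_\rel(X',L)\leq a\,i_\rel(X,L)$ and $|gX'|\leq a|gX|$ for all $g\in\B_T$. Two interior
summands cancel in $\cone(f)$, so $|hX'|\leq a|hX|-2$. Hence
\[
\kappa a\nu(X)\geq\Psi(X')\geq a\Psi(X)+2\epsilon_h
>(\kappa-\varepsilon)a\nu(X)+2\epsilon_h .
\]
Here $a\nu(X)$ is bounded above and $\epsilon_h$ is bounded away from zero, independently
of $\varepsilon$. This is a contradiction for small $\varepsilon$.
\end{proof}

\section{The collar theorem}\label{sec:collar}

From now on $\Gamma$ is connected and of indefinite type, unless stated otherwise.

\begin{definition}
A weighted object $L$ of $\cK$ is \emph{filling} if the numbers $d_s(gL)$, for $g\in\B$
and $s\in S$, have a positive lower bound.
\end{definition}

\begin{theorem}[Collar theorem]\label{collar}
Let $L$ be filling. There are $g\in\B$, a spherical subset $T\subset S$ and a vector $u>0$
in $\R^S$ with the following properties, where $p=(b-2I)u$:
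\begin{enumerate}[(i)]
\item $p\geq0$, and $p_s=0$ for $s\in T$;
\item $u_t=d_t(gL)$ for $t\in S\setminus T$;
\item for every $X\in\cK^+$,
\[
i(X,gL)\ \geq\ \sum_{s\in S}\big(p_s\,d_s(X)+u_s\,d_{s'}(X)\big).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: choosing the position.}
Rescale the Perron--Frobenius vector so that $d(gL)\geq v$ for all $g$. Call a triple
$(g,T,u)$ \emph{admissible} if $u\geq v$, $Cu\leq0$, and
\[
u_t=d_t(gL)\quad(t\in S\setminus T),\qquad
u_s\leq\inf_{h\in\B_T}d_s(hgL)\quad(s\in T).
\]
The triple $(1,S,v)$ is admissible. Choose an admissible triple with $|T|$ minimal. For
this $g$ and $T$ the admissible $u$ form a compact set, and we choose one with
$\sum_su_s$ maximal.

Suppose that $(Cu)_s<0$ for some $s\in T$. Raising $u_s$ by at most $\frac12|(Cu)_s|$
preserves the condition $Cu\leq0$. By maximality, $u_s$ must equal the infimum above.
Choose $h\in\B_T$ with $d_s(hgL)\leq u_s+\frac12|(Cu)_s|$, and raise $u_s$ to $d_s(hgL)$.
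Since $h$ does not change the coordinates outside $T$, this gives an admissible triple
$(hg,T\setminus\{s\},u')$, a contradiction. So (i) and (ii) hold.

We have $T\neq S$, since $Cu=0$ would force $\varrho=2$. As $\Gamma$ is connected, every
component of $T$ has a neighbour outside $T$. So on each component $C_Tu|_T$ is
non-negative and non-zero. By the Perron--Frobenius theorem, $T$ is spherical.

\emph{Step 2: restriction to $T$.}
Replace $L$ by $gL$. If $T$ is empty, (iii) is \eqref{euler}, so assume that it is not.
Call the colours of $\Gamma^+$ that are not in $T$ \emph{outer}. Extend $u$ by zero on the
leaves, so that $u=d(L)$ on all outer colours.

Define an additive functor $\Res$ to projective $A$-modules as follows. It fixes $P_{s,D}$
for $s\in T$, and it sends $P_{t,D}$, for $t$ outer, to
$\bigoplus_{s\in T}P_{s',D_{st}\otimes D}$. In other words, an outer summand is replaced by
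one leaf summand for each edge joining it to an interior vertex, and arrows along that edge
become arrows to or from that leaf. Outer loops, and arrows between outer vertices, are sent
to zero.

This functor commutes with $-\otimes H$. It preserves all morphisms to and from the interior
projectives, so it commutes with $\B_T$. It takes a minimal complex $X$ to a minimal framed
complex with
\[
n_s(\Res X)=\sum_{t\text{ outer}}b_{st}d_t(X).
\]
By (i) and (ii) we have $n(\Res L)=C_Tu|_T$, and by admissibility
$d(h\Res L)\geq u|_T$ for all $h\in\B_T$. Proposition~\ref{harmonic} gives
\begin{equation}\label{inner}
i_\rel(\Res X,\Res L)\geq\sum_{s\in T}\ \sum_{t\text{ outer}}d_t(X)\,b_{ts}\,u_s .
\end{equation}

\emph{Step 3: the outer colours.}
Let $X$ and $Y$ be minimal. As a graded space, their morphism complex is
\[
\Hom_\rel(\Res X,\Res Y)\oplus O^0\oplus O^1\oplus O^2,
\]
where $O^\ell$ consists of the components of length $\ell$ between outer summands. In the
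matrix of the differential, delete the columns of $O^0$ and the rows of $O^2$. Apart from
zero rows and columns, what is left is the differential of $\Hom_\rel$. So the two ranks
differ by at most $\dim O^0+\dim O^2$. The dimension of the cohomology is therefore at least
that for $\Hom_\rel$ plus $\dim O^1-\dim O^0-\dim O^2$.

Take weighted dimensions and sum over the terms $Y$ of $L$. This gives
\[
i(X,L)\geq i_\rel(\Res X,\Res L)
+\sum_{t,r\text{ outer}}d_t(X)\,b_{tr}\,u_r-2\sum_{t\text{ outer}}d_t(X)\,u_t .
\]
By \eqref{inner}, the right side is at least
$\sum_{t\text{ outer}}d_t(X)\,(bu-2u)_t$, computed in $\Gamma^+$. The coefficient is $p_t$
for $t\in S\setminus T$, and it is $u_s$ for the leaf $t=s'$. This is (iii).
\end{proof}

We shall use the theorem through one consequence. Let $k\in\B$ and $t\in S$. The only leaf
summand of $k^{-1}E_t$ is $E_t$, and $d_t(kgL)=i(k^{-1}E_t,gL)$ by \eqref{leaf}. So (iii)
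gives
\begin{equation}\label{use}
d_t(kgL)\ \geq\ u_t+\sum_{r\in S}p_r\,d_r(k^{-1}E_t).
\end{equation}

\section{Dilatations and the classification theorem}\label{sec:class}

\subsection{Essential braids move the leaves}

\begin{lemma}\label{move}
Let $\beta$ be essential. For distinct $r,t\in S$,
\[
d_t(\beta^{\pm1}E_t)\geq1\qquad\text{and}\qquad
d_r(\beta E_t)+d_r(\beta^{-1}E_t)\geq b_{rt}.
\]
\end{lemma}
\begin{proof}
Let $X$ and $Y$ be the minimal models of $\beta E_t$ and $\beta E_r$. If $d_t(X)=0$, the
leaf summand of $X$ has no neighbour and splits off. Since $X$ is indecomposable,
$X\cong E_t$, which contradicts Theorem~\ref{action}(ii). The same argument applies to
$\beta^{-1}$.

By \eqref{leaf} we have $d_r(\beta^{-1}E_t)=i(E_t,\beta E_r)=d_t(Y)$. Suppose that
$d_r(X)+d_t(Y)<b_{rt}$. Since $b_{rt}\leq2$, one term vanishes, and by symmetry we may
assume $d_t(Y)=0$. Moreover, $X$ has at most one summand of colour $r$.

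Fix a summand $P_\alpha$ of $X$ of colour $t$. Choose a neighbour $\gamma$ of $\alpha$ of
colour $r$, if possible such that $P_\gamma$ does not occur in $X$. If this is not possible,
then $\gamma$ is the only neighbour of that colour, and \eqref{weights} gives
\[
w_\gamma=d_r(X)<b_{rt}w_\alpha=n_{\alpha\gamma}w_\gamma,
\]
so that $n_{\alpha\gamma}\geq2$. Since $d_r(Y)>0$, we can choose a simple $H$ and a summand
$P_\gamma$ of $Y\otimes H$.

Consider the $n_{\alpha\gamma}$-dimensional space of maps $X\to Y\otimes H$ whose only
component is a map of length one between these two summands. Recall that $Y\otimes H$ has no
summand of colour $t$. So such a map is a cycle as soon as it composes to zero with the
component $P_\gamma\to P_\alpha$ of $\partial_X$. It is a boundary only if it is a multiple
of the component $P_\alpha\to P_\gamma$ of $\partial_X$. If $P_\gamma$ does not occur in
$X$, both components are absent. Otherwise $n_{\alpha\gamma}\geq2$, and at most one of them
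is non-zero, by cohomological degree. In either case $\Hom^*(X,Y\otimes H)\neq0$. But this
space is isomorphic to $\Hom^*(E_t,E_r\otimes H)=0$.
\end{proof}

\subsection{The bound on dilatations}
\begin{proof}[Proof of the inequality in Theorem~\ref{thmB}]
Let $\mu>\lambda(\beta)$ and put $\kappa=\mu+\mu^{-1}-2>0$. By Lemma~\ref{inverse},
\[
L=\sum_{n\in\Z}\mu^{-|n|}\beta^nG
\]
is a weighted object. For any $g\in\B$, the shifts of the objects $gG\otimes H$
split-generate $\cK$, so $gG$ has a summand of every colour in $S$. Hence $L$ is filling.

Take $g,T,u,p$ from Theorem~\ref{collar} and put $k=g\beta g^{-1}$, which is essential. We
have $\mu^{-|n-1|}+\mu^{-|n+1|}\leq(\kappa+2)\mu^{-|n|}$ for all $n$. So for $t\notin T$,
\[
d_t(kgL)+d_t(k^{-1}gL)\leq(\kappa+2)\,d_t(gL)=(\kappa+2)u_t .
\]
By \eqref{use} and Lemma~\ref{move}, the left side is at least $2u_t+2p_t+(bp)_t$. Thus
\begin{equation}\label{key}
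2p_t+(bp)_t\leq\kappa u_t
\end{equation}
for $t\notin T$. In particular $p\leq\frac\kappa2u$ on all of $S$. For $t\in T$ we have
$p_t=0$ and $(bu)_t=2u_t$, so $(bp)_t\leq\frac\kappa2(bu)_t=\kappa u_t$. Hence \eqref{key}
holds for every $t\in S$.

Since $p=(b-2I)u$, this reads $(b^2-4I)u\leq\kappa u$. Pairing with $v$ gives
$\varrho^2-4\leq\kappa$, that is, $\mu\geq\lambda_\Gamma$. Now let $\mu$ decrease to
$\lambda(\beta)$.
\end{proof}

\subsection{Growth of spherical objects}
\begin{lemma}\label{fills}
Suppose that $\beta$ normalises no non-trivial proper parabolic subgroup, and let $X=aP_s$
with $a\in\B$. For all $g\in\B$ and $t\in S$, there is $0\leq n\leq|S|$ with
$d_t(g\beta^nX)\geq1$.
\end{lemma}
\begin{proof}
Suppose not, and put $\tau_n=\beta^na\sigma_sa^{-1}\beta^{-n}$. For $0\leq n\leq|S|$ and
$k=g\beta^na$, we have $i(P_s,k^{-1}E_t)=d_t(kP_s)=0$. So $\Hom^*(P_\alpha,k^{-1}E_t)=0$
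for all $\alpha$ of colour $s$, and $\sigma_s$ fixes $k^{-1}E_t$. By
Theorem~\ref{action}(ii), $\tau_n\in g^{-1}\B_{S\setminus\{t\}}g$.

Let $Q_j$ be the parabolic closure of $\{\tau_0,\dots,\tau_j\}$. Then
$Q_0\subseteq\dots\subseteq Q_{|S|}$ are non-trivial and proper, so $Q_j=Q_{j+1}$ for some
$j$ by Theorem~\ref{parabolic}. The subgroup $\beta Q_j\beta^{-1}$ is the parabolic closure
of $\{\tau_1,\dots,\tau_{j+1}\}$, so it lies in $Q_j$. A strict inclusion would give an
infinite strictly decreasing chain of parabolic subgroups. So $\beta$ normalises $Q_j$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $\beta$ and $X$ be as in Lemma~\ref{fills}. Note that $\beta$ is essential. Suppose that
$\limsup|\beta^nX|^{1/n}<\mu<\varrho-1$. Then $L=\sum_{n\geq0}\mu^{-n}\beta^nX$ is a
weighted object, and it is filling by Lemma~\ref{fills}. Take $g,T,u,p$ from
Theorem~\ref{collar} and put $k=g\beta g^{-1}$.

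Since $v\cdot p=(\varrho-2)\,v\cdot u$, there is $t$ with $p_t\geq(\varrho-2)u_t>0$, and
this $t$ is not in $T$. By the choice of weights, \eqref{use} and Lemma~\ref{move},
\[
\mu u_t=\mu\,d_t(gL)\geq d_t(kgL)\geq u_t+p_t\geq(\varrho-1)u_t .
\]
This is a contradiction.
\end{proof}

\subsection{Example: bipartite Coxeter braids}\label{sec:example}
Let $S=S_+\sqcup S_-$ be a bipartition of $\Gamma$. Put
$\sigma_\pm=\prod_{s\in S_\pm}\sigma_s$, and let $w_\pm$ be the corresponding products of
reflections of $\R^S$. The \emph{bipartite Coxeter braid} is $c=\sigma_+\sigma_-$. It is
essential, because its image $w=w_+w_-$ lies in no proper parabolic subgroup of the Coxeter
group \cite{Paris}. It is classical that $w$ has spectral radius $\lambda_\Gamma$; see
\cite{McM}.

We compute $\lambda(c)$ as one does with reflection functors. Say that an indecomposable
minimal complex has \emph{type $+$} if its differential consists only of arrows from $S_+$
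to $S_-$, and define \emph{type $-$} likewise. Each $P_s$ has both types.

Let $Y$ have type $+$. If $Y$ is a single projective with colour in $S_-$, then $\sigma_-Y$
is a shift of $Y$. Otherwise $\inn_\alpha$ is onto for all $\alpha$ with colour in $S_-$,
because $Y$ is indecomposable. Since $\partial$ vanishes on these summands, the cancellation
in Lemma~\ref{formula} creates no new components. It replaces $M_\alpha$ by
$\ker\inn_\alpha$, which maps by arrows to the summands with colour in $S_+$. In both cases
$\sigma_-Y$ has type $-$, and $d(\sigma_-Y)=\pm w_-d(Y)$. The same holds with the two signs
exchanged.

Hence $d(c^nP_s)=\pm w^ne_s$ for all $n\geq0$, and $\lambda(c)=\lambda_\Gamma$. This
completes the proof of Theorem~\ref{thmB}.

\subsection{Example: $E_{10}$ and Lehmer's number}
McMullen \cite[Theorem 1.1]{McM} proved that an element of a Coxeter group has spectral
radius either $1$ or at least $\Leh$ in the geometric representation. The value $\Leh$ is
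attained by the Coxeter element of the tree $E_{10}$.

\begin{proof}[Proof of Corollary~\ref{corC}]
The bipartite double cover of $\Gamma$ has the same spectral radius $\varrho$, so its
bipartite Coxeter element has spectral radius $\lambda_\Gamma$. Hence
$\lambda_\Gamma\geq\Leh$. The first two assertions now follow from Theorem~\ref{thmB}.

Now let $\Gamma$ be arbitrary. After conjugating, assume that $\beta\in\B_J$ with $|J|$ as
small as possible. Write $\beta=\prod_j\beta_j$ according to the components $J_j$ of $J$.
Each $\beta_j$ is essential in $\B_{J_j}$. For $s\in J_j$ we have
$\beta^nP_s\cong\beta_j^nP_s$, and this complex can be computed in the category of the graph
$J_j$. If $J_j$ is of indefinite type, it follows that
$\lambda(\beta)\geq\lambda_{J_j}\geq\Leh$.
\end{proof}

\section*{Afterword: what remains}
The condition $\varrho>2$ supplies the positive vector with $Cv<0$ from which the collar
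theorem starts, and our argument says nothing about spherical and affine graphs. No bound like
Corollary~\ref{corC} can hold for them, since the least dilatation of a pseudo-Anosov braid on
$n$ strands tends to $1$ as $n$ grows.

The definition of a pseudo-Anosov autoequivalence in \cite{FFHKL} asks that all non-zero
objects grow at the \emph{same} exponential rate. Theorem~\ref{thmA} gives exponential growth
of every object $gP_s$, with a uniform lower bound, but we have not shown that these rates
agree. We have also not determined the least dilatation for an individual graph that is not
bipartite.

\end{document}
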